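# Balanced Sampling with Komlós and Kadison–Singer Accuracy in Every Sample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drawing a sample amounts to rounding a vector of inclusion probabilities to zeros and ones. Two dimension-free rounding theorems are known. The Komlós bound controls any number of totals, and the Kadison–Singer bound controls a matrix of second moments. Each provides its own sample. We prove that one sample can achieve both bounds, with no logarithmic loss and no condition on the norms of the individual variables. More precisely, for arbitrary inclusion probabilities there is an unbiased design in which every sample satisfies the two bounds and is a basis of a prescribed matroid, so that sample sizes and stratum sizes can be kept exact. The variance of every Horvitz–Thompson estimator is at most four times its value under Poisson sampling. The proof is self-contained. It imposes exact constraints on the leading principal components of a few quadratic forms and counts the dimensions that remain. As a consequence, under a bounded leverage condition, a sample size proportional to the number of auxiliary variables suffices for every sample to admit exact calibration weights close to the design weights.

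## 1. Introduction

Balanced sampling uses auxiliary information at the selection stage, so that the Horvitz–Thompson estimators of known totals are nearly exact. In the cube method of Deville and Tillé (2004), the inclusion probabilities follow a martingale that preserves these totals until few units are undecided. The last units must then be rounded, and the guaranteed error grows linearly with the number of auxiliary variables.

With many variables a second difficulty appears. Regression and calibration require the inverse of a sample matrix of second moments. In dimension $r$, simple random sampling may need of order $r\log r$ units before this matrix is invertible, while balancing all its entries would take of order $r^2$ constraints.

Each difficulty corresponds to a central problem in discrepancy theory. The first is the Komlós problem. After the bounds of Banaszczyk (1998) and Bansal and Jiang (2025), it was solved by Guo, Fang and Lu (2026a); see also Karingula and Lovett (2026). The second is Weaver's (2004) form of the Kadison–Singer problem. It was solved by Marcus, Spielman and Srivastava (2015), with extensions by Brändén (2018) and Kyng, Luh and Song (2020). Exact combinatorial constraints were treated by Király, Lau and Singh (2012) and Bansal (2019) for totals, and by Harvey and Olver (2014) and Anari and Oveis Gharan (2014) for matrices.

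We consider the question of whether the two bounds can be attained by the same sample. The existence theorems do not answer it, since each may be satisfied by an exponentially small fraction of the samples. Nor can the totals be passed to the Kadison–Singer theorem as diagonal matrices, because the trace then measures an $\ell_1$ norm instead of a Euclidean norm. Subgaussian signings, such as those of the Gram–Schmidt walk (see Harshaw *et al.*, 2024), control both errors, but lose the square root of a logarithm of the dimension in each. We know of no earlier simultaneous bound without such a loss.

We answer the question in the affirmative, for arbitrary inclusion probabilities and under an arbitrary matroid constraint. Each requirement is encoded by a closed subset of the cube in which one can move along most directions from every point. Such sets can be intersected.

Several ingredients are borrowed. Dimension counting goes back to Beck and Fiala (1981), and the control of variances by isotropic moves to Bansal and Garg (2017) and Bansal (2019). Barriers that reserve room for the remaining variance appear in Bansal, Laddha and Vempala (2022). The use of the top eigenvalue of a Gram matrix to limit the number of tight rows comes from Guo, Fang and Lu (2026b). Our matrix certificate is a barrier in the manner of Batson, Spielman and Srivastava (2012), made self-consistent as in Lehner's (1999) formula and in the algorithmic proofs of Kadison–Singer by Ezeunala and Jiang (2026) and Kathuria (2026). The 2026 preprints are credited from memory, and none of their results is used in our proofs.

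Section 2 sets the notation and Section 3 states the main result. Section 4 describes the rounding method. Section 5 deals with calibration, Section 6 with spanning trees, and Section 7 discusses the limits of the results. All proofs are in the Appendix.

## 2. Balanced sampling with many auxiliary variables

Let $U=\{1,\dots,N\}$ be a finite population. A random sample $s\subset U$ has indicators $I_k=\mathbf 1_{\{k\in s\}}$ and inclusion probabilities $\pi_k=E(I_k)$. When these are positive, the Horvitz–Thompson estimator of $t_y=\sum_{k\in U}y_k$ is $\hat t_y=\sum_{k\in s}y_k/\pi_k$.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm and $\preceq$ for the Loewner order. The letter $C$ denotes an absolute constant, not always the same.

Each unit carries a vector $a_k\in\mathbb R^p$ and a positive semidefinite $r\times r$ matrix $A_k$. Typically $a_k$ is proportional to $x_k/\pi_k$, where $x_k$ contains the auxiliary variables, and $A_k$ is the contribution of unit $k$ to a standardized matrix of second moments. No relation between $a_k$ and $A_k$ is assumed. The errors to be controlled are
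$$
\sum_{k\in U}(I_k-\pi_k)a_k\qquad\text{and}\qquad\sum_{k\in U}(I_k-\pi_k)A_k .
$$

Some constraints must hold exactly. We describe them by a family $\mathcal B$ of admissible samples, which is either the family of all subsets of $U$ or the family of bases of a matroid on $U$. The second case includes samples of fixed size and stratified samples with fixed stratum sizes.

## 3. Simultaneous balance of totals and second moments

We make the following assumptions.

- **(A1)** The vector $\pi$ lies in the convex hull of the indicator vectors of the members of $\mathcal B$.
- **(A2)** $|a_k|\le1$ for all $k$.
- **(A3)** $\sum_{k\in U}\pi_kA_k\preceq I$, and $\operatorname{tr}A_k\le\varepsilon$ for all $k$, where $\varepsilon>0$.

Condition (A1) is necessary for any admissible design to exist. Conditions (A2) and (A3) only fix the scales. In particular, $N$, $p$ and $r$ are arbitrary, and no bound is placed on $\sum_ka_{kj}^2$ for an individual variable $j$.

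**Proposition 1.** *Under (A1)–(A3), there is a sampling design on $\mathcal B$ with inclusion probabilities $\pi_k$ such that every sample of positive probability satisfies*
$$
\Big\|\sum_{k\in U}(I_k-\pi_k)a_k\Big\|_\infty\le C, \tag{3.1}
$$
$$
\Big\|\sum_{k\in U}(I_k-\pi_k)A_k\Big\|\le C(\sqrt\varepsilon+\varepsilon), \tag{3.2}
$$
*and such that, for all $v\in\mathbb R^N$,*
$$
\operatorname{Var}\Big(\sum_{k\in U}v_kI_k\Big)\le4\sum_{k\in U}\pi_k(1-\pi_k)v_k^2 . \tag{3.3}
$$

With $\pi_k=1/2$ and no exact constraint, (3.1) is the Komlós theorem and (3.2) contains Weaver's statement.

The orders cannot be improved. A single unit with $\pi_1=1/2$ shows that the constant in (3.1) and the term $\varepsilon$ in (3.2) are needed. For the term $\sqrt\varepsilon$, take as units the edges of a complete graph on $r$ vertices, with probabilities $1/2$ and $A_{\{i,j\}}=(e_i-e_j)(e_i-e_j)^T/r$, so that $\varepsilon=2/r$. Every off-diagonal entry of the error equals $\pm1/(2r)$, and its spectral norm is therefore at least $\sqrt{r-1}/(2r)$.

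As an example, suppose that the units are classified by $t$ categorical variables. Taking for $a_k$ the vector of category indicators divided by $\sqrt t$, all marginal counts are within $C\sqrt t$ of their expectations, whatever the number of categories. This holds together with exact stratum sizes and with (3.2).

The design also has a model-assisted interpretation. Let $\kappa=\max_k|x_k|/\pi_k$ and $a_k=x_k/(\kappa\pi_k)$. Applying (3.1) to the fitted values and (3.3) to the residuals gives, for every study variable $y$ and every $\beta$,
$$
\operatorname{Var}(\hat t_y)^{1/2}\le2\Big(\sum_{k\in U}\frac{1-\pi_k}{\pi_k}(y_k-x_k^T\beta)^2\Big)^{1/2}+C\kappa\|\beta\|_1 .
$$

## 4. Rounding inside flexible sets

For $\xi\in[-1,1]^m$, let $F(\xi)=\{k:|\xi_k|<1\}$ be the set of free coordinates. We call a closed set $K\subset[-1,1]^m$ **$\alpha$-flexible** if, for every $\xi\in K$, there is a subspace $H\subset\mathbb R^{F(\xi)}$ of codimension at most $\alpha|F(\xi)|$ with the following property: for each $h\in H$, we have $\xi+th\in K$ whenever $|t|$ is small enough.

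The intersection of an $\alpha$-flexible set and an $\alpha'$-flexible set is $(\alpha+\alpha')$-flexible. This is what allows the requirements to be combined.

**Proposition 2.** *Let $K$ be $\alpha$-flexible with $\alpha<3/4$, and let $\xi^0\in K$. There is a random point of $K\cap\{-1,1\}^m$ with mean $\xi^0$ whose covariance matrix $\Sigma$ satisfies $\Sigma\preceq4\operatorname{diag}(\Sigma)$.*

The main work is to enclose each of the two requirements in a flexible set. Put $C_0=10^6$.

**Proposition 3.** *If $|a_k|\le1$ for $k\le m$, every $\xi^0\in[-1,1]^m$ belongs to a $0.14$-flexible set on which $\|\sum_k(\xi_k-\xi_k^0)a_k\|_\infty\le C_0$.*

**Proposition 4.** *If $A_k\succeq0$, $\sum_{k\le m}A_k\preceq I$ and $\operatorname{tr}A_k\le\varepsilon$, every $\xi^0\in[-1,1]^m$ belongs to a $0.09$-flexible set on which $\|\sum_k(\xi_k-\xi_k^0)A_k\|\le C_0\sqrt\varepsilon$.*

In both constructions, a move has a second-order cost and a second-order gain. The cost is a quadratic form whose trace is small relative to the gain. We therefore require the move to be orthogonal to the leading principal components of the cost. These are few, and on their orthogonal complement the gain prevails. A matroid constraint removes at most half of the dimensions, and $0.14+0.09+0.5<3/4$.

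## 5. Calibration with weights close to the design weights

Calibration (Deville and Särndal, 1992) looks for weights $w_k$, close to $1/\pi_k$, such that $\sum_{k\in s}w_kx_k=t_x$. Here $x_k\in\mathbb R^r$. Suppose that $M=\sum_{k\in U}x_kx_k^T/\pi_k$ is invertible, and put
$$
u_k=M^{-1/2}x_k/\pi_k,\qquad\varepsilon=\max_k|u_k|^2 .
$$

**Proposition 5.** *There is an absolute $\varepsilon_0>0$ with the following property. If $0<\pi_k\le1/2$ for all $k$ and $\varepsilon\le\varepsilon_0$, there is a design with inclusion probabilities $\pi_k$ in which every sample admits weights satisfying*
$$
\sum_{k\in s}w_kx_k=t_x,\qquad\max_{k\in s}|\pi_kw_k-1|\le C\sqrt\varepsilon .
$$
*If $\pi_k$ is one of the auxiliary variables and $n=\sum_k\pi_k$ is an integer, the design can be chosen of fixed size $n$.*

With equal probabilities, $\varepsilon=n^{-1}\max_kx_k^T(N^{-1}\sum_\ell x_\ell x_\ell^T)^{-1}x_k$. This is $O(r/n)$ when the leverages are within a constant factor of their mean. A sample size of order $r$ then guarantees positive calibration weights.

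For the indicators of $r$ large groups of equal size, $r$ units are necessary under any design, and simple random sampling needs of order $r\log r$. The proof uses (3.1) and (3.2) in the same rounding step. The first keeps each correction small, and the second ensures that the retained units can absorb the next correction.

## 6. Application to spanning trees

Let $U$ be the edge set of a connected graph with Laplacian $L=\sum_eb_eb_e^T$, where the $b_e$ are the incidence vectors. Suppose that all effective resistances $R_e=b_e^TL^+b_e$ are at most $\rho$. They are the inclusion probabilities of the uniform spanning tree, so (A1) holds with $\pi_e=R_e$. Condition (A3) holds with $\varepsilon=1$ and $A_e=\rho^{-1}(L^+)^{1/2}b_eb_e^T(L^+)^{1/2}$.

Consider any family of edge sets $S_j$ in which each edge appears at most $t$ times. Proposition 1 gives a random spanning tree $T$ with marginals $R_e$ that always satisfies
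$$
L_T\preceq C\rho L\qquad\text{and}\qquad\max_j\Big||T\cap S_j|-\sum_{e\in S_j}R_e\Big|\le C\sqrt t .
$$
The first inequality alone is the spectral thinness bound of Harvey and Olver (2014). The second shows, for instance, that such a tree can also have every degree within an additive constant of its expected degree in the uniform spanning tree.

## 7. Discussion and concluding remarks

The Komlós and Kadison–Singer bounds are compatible with each other, with unbiasedness, with an exact matroid constraint, and with a variance comparable to that of Poisson sampling. The contribution is this compatibility, together with the fact that each bound can be maintained while giving up only a small fraction of the available directions.

Our results are existence statements. The constants are far too large for practical use, and we have not turned the extremal arguments into an algorithm with a proved running time. We also give no lower bound on the second-order inclusion probabilities, which unbiased variance estimation would require. Finally, Proposition 5 asserts that good weights exist. It does not say that they are the unrestricted chi-square calibration weights.

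## References

Anari, N. and Oveis Gharan, S. (2014). The Kadison–Singer problem for strongly Rayleigh measures and applications to asymmetric TSP. Preprint.

Banaszczyk, W. (1998). Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures Algorithms*, **12**, 351–360.

Bansal, N. (2019). On a generalization of iterated and randomized rounding. *Proceedings of STOC*.

Bansal, N. and Garg, S. (2017). Algorithmic discrepancy beyond partial coloring. *Proceedings of STOC*.

Bansal, N. and Jiang, H. (2025). Decoupling via affine spectral-independence: Beck–Fiala and Komlós bounds beyond Banaszczyk. Preprint.

Bansal, N., Laddha, A. and Vempala, S. (2022). A unified approach to discrepancy minimization. *Proceedings of APPROX/RANDOM*.

Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. *SIAM J. Comput.*, **41**, 1704–1721.

Beck, J. and Fiala, T. (1981). "Integer-making" theorems. *Discrete Appl. Math.*, **3**, 1–8.

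Brändén, P. (2018). Hyperbolic polynomials and the Kadison–Singer problem. Preprint.

Deville, J.-C. and Särndal, C.-E. (1992). Calibration estimators in survey sampling. *J. Amer. Statist. Assoc.*, **87**, 376–382.

Deville, J.-C. and Tillé, Y. (2004). Efficient balanced sampling: the cube method. *Biometrika*, **91**, 893–912.

Ezeunala and Jiang (2026). Preprint on a polynomial-time algorithm for the Kadison–Singer problem.

Guo, Fang and Lu (2026a, 2026b). Preprints on the Komlós conjecture and on its algorithmic version.

Harshaw, C., Sävje, F., Spielman, D. A. and Zhang, P. (2024). Balancing covariates in randomized experiments with the Gram–Schmidt walk design. *J. Amer. Statist. Assoc.*, **119**, 2934–2946.

Harvey, N. J. A. and Olver, N. (2014). Pipage rounding, pessimistic estimators and matrix concentration. *Proceedings of SODA*.

Karingula and Lovett (2026). Preprint on an elementary proof of the Komlós conjecture.

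Kathuria (2026). Preprints on free probability and matrix discrepancy.

Király, T., Lau, L. C. and Singh, M. (2012). Degree bounded matroids and submodular flows. *Combinatorica*, **32**, 703–720.

Kyng, R., Luh, K. and Song, Z. (2020). Four deviations suffice for rank 1 matrices. *Adv. Math.*, **375**, 107366.

Lau, L. C., Ravi, R. and Singh, M. (2011). *Iterative Methods in Combinatorial Optimization*. Cambridge University Press.

Lehner, F. (1999). Computing norms of free operators with matrix coefficients. *Amer. J. Math.*, **121**, 453–486.

Marcus, A. W., Spielman, D. A. and Srivastava, N. (2015). Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem. *Ann. of Math.*, **182**, 327–350.

Weaver, N. (2004). The Kadison–Singer problem in discrepancy theory. *Discrete Math.*, **278**, 227–239.

## Appendix: Proofs

We set $c=10^5$ and $\tau_k=2-\xi_k^2\in[1,2]$. We repeatedly use the fact that a nonnegative quadratic form of trace $T$ has at most $T/\lambda$ eigenvalues larger than $\lambda$. We also use the Perron–Frobenius theorem, including the monotonicity of the largest eigenvalue of a nonnegative matrix in its entries.

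### Proof of Proposition 2

Fix a positive definite matrix $Y$ and let $f(\xi)=\xi^TY\xi-4\sum_kY_{kk}\xi_k^2$. Consider $\xi\in K$ with $F=F(\xi)\ne\emptyset$, and its subspace $H$, which has dimension greater than $|F|/4$. With respect to the norm $(\sum_kY_{kk}h_k^2)^{1/2}$, the form $h^TYh$ has trace $|F|$ on $\mathbb R^F$, hence at most $|F|$ on $H$. So some $h\in H$ has $f(h)<0$.

Among the probability measures on $K$ with mean $\xi^0$, choose one that minimizes $Ef$. By compactness and Carathéodory's theorem, it exists and can be taken finitely supported. If an atom $\xi$ were not a vertex of the cube, splitting it equally between $\xi+th$ and $\xi-th$ would decrease $Ef$. The minimizer is thus supported on vertices, and $Ef\le f(\xi^0)$. In terms of its covariance matrix,
$$
\operatorname{tr}\big(Y(\Sigma-4\operatorname{diag}\Sigma)\big)\le0 .
$$

As the law ranges over those on $K\cap\{-1,1\}^m$ with mean $\xi^0$, the matrices $\Sigma-4\operatorname{diag}\Sigma$ form a compact convex set. If this set missed the negative semidefinite cone, some $Y\succeq0$ would separate the two strictly, and so would a nearby $Y\succ0$. This contradicts the last inequality. $\square$

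### Proof of Proposition 3

Let $(b_{jk})$ be the matrix whose $k$th column is $(a_k,-a_k)$, so that $\sum_jb_{jk}^2\le2$. It suffices to bound each $\sum_kb_{jk}(\xi_k-\xi_k^0)$ from above. Put $\theta=1/80$.

**The set.** A certificate for $\xi$ consists of a set $D\subset\{k:|\xi_k|=1\}$, a set of rows called *idle*, and for each other row a set $S_j\subset\{k\notin D:b_{jk}\ne0\}$. For a non-idle row define
$$
q_j=(b_{jk}^2\mathbf 1_{\{k\in S_j\}})_k,\qquad\sigma_j=\Big(\sum_{k\in S_j}b_{jk}^2\tau_k\Big)^{1/2},
$$
$$
s_j=10c-\sum_{k\in D\cup S_j}b_{jk}(\xi_k-\xi_k^0)-2\sum_{k\notin D\cup S_j}|b_{jk}|-c\sigma_j .
$$
Define also
$$
\Gamma=\sum_{j:S_j\ne\emptyset}s_j^{-4}q_jq_j^T,\qquad\Delta=\frac\theta8\operatorname{diag}\Big(\sum_{j\text{ idle}}b_{jk}^2\Big)_k\preceq\frac\theta4I .
$$
The certificate is valid if:

1. $\sum_kb_{jk}(\xi_k-\xi_k^0)=0$ for every idle row;
2. $s_j\ge0$ for every other row, with $s_j>0$ when $S_j\neq\emptyset$;
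3. $\lambda_{\max}(\Gamma+\Delta)\le\theta$.

Let $K$ be the set of points with a valid certificate. There are finitely many certificates, and condition 3 forces $s_j^4\ge b_{jk}^4/\theta$ for $k\in S_j$. Hence $K$ is closed. It contains $\xi^0$, with all rows idle. Conditions 1 and 2 give the required bound $10c=C_0$ on $K$.

**Simplifying a certificate.** Fix $\xi\in K$ and $F=F(\xi)$. The following operations preserve validity.

First, enlarge $D$ to the complement of $F$ and remove its elements from all the $S_j$. No $s_j$ decreases and no entry of $\Gamma$ increases.

Second, if an idle row has $\sum_{k\in F}b_{jk}^2\le40$, make it non-idle with $S_j=\{k\in F:b_{jk}\ne0\}$. Then $s_j\ge10c-c\sqrt{80}\ge c$. By Cauchy–Schwarz,
$$
s_j^{-4}q_jq_j^T\preceq40c^{-4}\operatorname{diag}(q_j)\preceq\frac\theta8\operatorname{diag}(b_{jk}^2)_k ,
$$
so $\Gamma+\Delta$ does not increase in the Loewner order.

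Third, if $k\in S_j$ and $|b_{jk}|\ge8\sigma_j/c$, remove $k$ from $S_j$. The two sums in $s_j$ lower it by at most $4|b_{jk}|$. The last term raises it by at least $cb_{jk}^2/(2\sigma_j)\ge4|b_{jk}|$. Again no entry of $\Gamma$ increases.

After finitely many operations, there are at most $|F|/20$ idle rows, and
$$
|b_{jk}|<8\sigma_j/c\qquad(k\in S_j). \tag{A.1}
$$

**Admissible directions.** We require $h\in\mathbb R^F$ to be orthogonal to the idle rows. Non-idle rows with $S_j=\emptyset$ are unaffected by the move. For the others, concavity of the square root gives
$$
s_j(\xi+th)\ge s_j+t\ell_j(h)+\frac{ct^2}{2\sigma_j}\sum_{k\in S_j}b_{jk}^2h_k^2,\qquad
\ell_j(h)=\sum_{k\in S_j}\Big(\frac{cb_{jk}^2\xi_k}{\sigma_j}-b_{jk}\Big)h_k . \tag{A.2}
$$
By (A.1), the coefficient of $h_k$ in $\ell_j$ is at most $9|b_{jk}|$ in absolute value.

Join two indices when they lie in a common $S_j$. The matrix $\Gamma+\Delta$ is block diagonal along the connected components, and an index in no $S_j$ contributes a constant diagonal entry. We treat each component $B$ of $\bigcup_jS_j$ separately, and restrict all sums and matrices to it.

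If its largest eigenvalue is below $\theta$, continuity suffices and no constraint is needed. Otherwise $\theta$ is a simple eigenvalue, with a positive unit eigenvector $v$. We have
$$
\sum_js_j^{-4}\|q_j\|_1^2=\mathbf 1^T\Gamma\mathbf 1\le\theta|B|. \tag{A.3}
$$
Call a row *tight* if $s_j<\sigma_j$. Since $\sigma_j^2\le2\|q_j\|_1$, inequality (A.3) shows that at most $4\theta|B|=|B|/20$ rows are tight. We impose $\ell_j(h)=0$ for these rows.

By (A.1) and (A.3), $\operatorname{tr}\Gamma\le128\theta|B|/c^2$. As $\Delta\preceq\theta I/4$, the matrix $\Gamma+\Delta$ has at most $512|B|/c^2$ eigenvalues above $\theta/2$. Let $\Pi$ be the projection onto their eigenvectors.

Replace $s_j(\xi+th)$ by the lower bound in (A.2). For small $t$ this can only increase the entries of the matrix, which becomes $\Gamma+\Delta+t\Gamma_1+t^2\Gamma_2+O(t^3)$, where
$$
\Gamma_1=-4\sum_j\frac{\ell_j(h)}{s_j^5}q_jq_j^T,\qquad
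\Gamma_2=\sum_j\Big(\frac{10\ell_j(h)^2}{s_j^2}-\frac{2c}{\sigma_js_j}\sum_{k\in S_j}b_{jk}^2h_k^2\Big)\frac{q_jq_j^T}{s_j^4}.
$$
We impose the linear conditions $\Pi\Gamma_1v=0$. The first-order variation $v^T\Gamma_1v$ of the top eigenvalue then vanishes. By second-order perturbation theory, the coefficient of $t^2$ is at most $v^T\Gamma_2v+(2/\theta)|\Gamma_1v|^2$.

Put $\omega_j=s_j^{-4}(q_j^Tv)^2>0$. The matrix with columns $s_j^{-2}q_j$ has squared norm $\|\Gamma\|\le\theta$, so
$$
|\Gamma_1v|^2\le16\theta\sum_j\omega_j\ell_j(h)^2/s_j^2 .
$$
Every row with $\ell_j(h)\neq0$ has $s_j\ge\sigma_j$. The coefficient of $t^2$ is therefore at most $Q(h)-2c\sum_kd_kh_k^2$, where
$$
Q(h)=42\sum_j\frac{\omega_j\ell_j(h)^2}{\sigma_js_j},\qquad d_k=\sum_{j:k\in S_j}\frac{\omega_jb_{jk}^2}{\sigma_js_j}>0 .
$$
With respect to the norm $(\sum_kd_kh_k^2)^{1/2}$, the trace of $Q$ is at most $42\cdot81|B|=3402|B|$. After at most $3402|B|/c$ further linear conditions, $Q(h)\le c\sum_kd_kh_k^2$. The coefficient of $t^2$ is then negative, unless $h$ vanishes on $B$, in which case the block does not change.

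The certificate thus remains valid for small $|t|$. The total number of conditions is at most
$$
\Big(\frac1{20}+\frac1{20}+\frac{512}{c^2}+\frac{3402}{c}\Big)|F|\le0.14|F|. \qquad\square
$$

### Proof of Proposition 4

Write $\tilde A_k=A_k\oplus A_k$ and $B_k=A_k\oplus(-A_k)$.

**The set.** A certificate for $\xi$ consists of $D\subset\{k:|\xi_k|=1\}$, a set $S\subset\{k\notin D:A_k\ne0\}$, and numbers $g_k\ge0$ for $k\in S$. Define
$$
Z=4\sqrt{c\varepsilon}\,I-\sum_{k\in D\cup S}(\xi_k-\xi_k^0)B_k-2\sum_{k\notin D\cup S}\tilde A_k-\sum_{k\in S}g_k\tau_k\tilde A_k .
$$
The certificate is valid if $Z\succeq0$ and
$$
\Psi_k:=c\lim_{\delta\downarrow0}\operatorname{tr}\big(\tilde A_k(Z+\delta I)^{-1}\big)\le g_k\qquad(k\in S).
$$

Let $K$ be the set of points with a valid certificate. The condition $Z\succeq0$ bounds $g$, and $\Psi_k$ is lower semicontinuous in $Z$, so $K$ is closed. The same condition gives $\|\sum_k(\xi_k-\xi_k^0)A_k\|\le4\sqrt{c\varepsilon}\le C_0\sqrt\varepsilon$ on $K$.

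At $\xi^0$, take $D=\emptyset$, $S=\{k:A_k\ne0\}$ and $g_k=\sqrt{c\varepsilon}$. Then $Z\succeq2\sqrt{c\varepsilon}\,I$ and $\Psi_k\le\sqrt{c\varepsilon}$. Hence $\xi^0\in K$.

**Simplifying a certificate.** Fix $\xi\in K$. Move all non-free indices to $D$, and then remove from $S$ every index with $g_k\ge4$. Both operations increase $Z$ and preserve validity.

Among the valid vectors $g$ that are coordinatewise at most the current one, choose one with minimal sum. Since $\Psi$ is increasing in $g$, replacing $g$ by $\Psi$ preserves validity. Therefore
$$
0<g_k=\Psi_k<4\qquad(k\in S).
$$

For $k\in S$, the ranges of $\tilde A_k$ and $B_k$ lie in the range of $Z$, because $\Psi_k$ is finite. Free coordinates outside $S$ do not affect $Z$. We may thus work on the range of $Z$, where $Z$ is positive definite and $\Psi$ is smooth near $(\xi,g)$.

Let $G=Z^+$, which is block diagonal like $Z$, and let
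$$
W_{k\ell}=\frac{\partial\Psi_k}{\partial g_\ell}=c\tau_\ell\operatorname{tr}(\tilde A_kG\tilde A_\ell G)\ge0 .
$$
Split $S$ into the connected components of the symmetric relation $W_{k\ell}>0$. The matrices $G^{1/2}\tilde A_kG^{1/2}$ from different components have orthogonal ranges. Hence $\Psi_k$ responds only to perturbations of $\xi$ and $g$ in its own component. We treat one component $B$ at a time, and let $\rho$ be the spectral radius of $W$ on $B$.

If $\rho>1$, subtracting from $g$ a small multiple of the positive right eigenvector gives a smaller valid vector, which contradicts minimality. If $\rho<1$, the implicit function theorem solves $g=\Psi$ at all nearby $\xi$, and no constraint is needed.

Suppose then that $\rho=1$. Let $v>0$ satisfy $v^TW=v^T$, and put $P=cG(\sum_kv_k\tilde A_k)G$. Then
$$
\operatorname{tr}(P\tilde A_k)=v_k/\tau_k\qquad(k\in B). \tag{A.4}
$$

**Expansion along a line.** Consider the path $(\xi+th,\ g+t\eta+t^2\zeta)$. Along it,
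$$
Z(t)=Z-tX-t^2\sum_k(\tau_k\zeta_k-2\xi_kh_k\eta_k-g_kh_k^2)\tilde A_k+O(t^3),
$$
where $X=\mathcal Uh+\mathcal V\eta$ and
$$
\mathcal Uh=\sum_kh_k(B_k-2\xi_kg_k\tilde A_k),\qquad\mathcal V\eta=\sum_k\tau_k\eta_k\tilde A_k .
$$
Define $(\mathcal RX)_k=c\operatorname{tr}(\tilde A_kGXG)$ and the Hilbert seminorm $\|X\|_P^2=\operatorname{tr}(PXGX)$. Expanding the inverse of $Z(t)$ gives
$$
\Psi(t)=g+t\mathcal RX+t^2(W\zeta+\nu)+O(t^3),
$$
where $\nu$ does not depend on $\zeta$. By (A.4),
$$
v^T\nu=\|X\|_P^2-\sum_k\frac{v_k}{\tau_k}(2\xi_kh_k\eta_k+g_kh_k^2). \tag{A.5}
$$

It suffices to arrange that $\eta=\mathcal RX$ and $v^T\nu<0$. Indeed, the range of $I-W$ is $v^\perp$, so we can choose $\zeta$ with
$$
(I-W)\zeta=\nu-\frac{v^T\nu}{v^T\mathbf 1}\mathbf 1 .
$$
Then $\zeta>W\zeta+\nu$ in every coordinate, and the certificate is valid along the path for small $|t|$.

**Admissible directions.** Use the norms
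$$
\|h\|_*^2=\sum_kv_kg_kh_k^2,\qquad\|\eta\|_\circ^2=\sum_kv_k\eta_k^2/g_k .
$$
By Cauchy–Schwarz, $(\mathcal RX)_k^2\le g_k\,c\operatorname{tr}(\tilde A_kGXGXG)$. Summing with weights $v_k/g_k$ gives
$$
\|\mathcal RX\|_\circ\le\|X\|_P . \tag{A.6}
$$

For positive semidefinite $A$ and $G'$ we have $AG'A\preceq\operatorname{tr}(AG')A$. Applying this to the two diagonal blocks and using (A.4),
$$
\|\alpha_1A_k\oplus\alpha_2A_k\|_P^2\le\max(\alpha_1^2,\alpha_2^2)\,\frac{g_kv_k}{c\tau_k}.
$$
As $g_k<4$, the squared Hilbert–Schmidt norms of $\mathcal U$ and $\mathcal V$ are at most $81|B|/c$ and $32|B|/c$.

The pairs $(h,\eta)$ solving $\eta=\mathcal R(\mathcal Uh+\mathcal V\eta)$ form a space of dimension at least $|B|$. Require $h$ to be orthogonal to the right singular vectors of $\mathcal U$ with singular value above $1/10$. Require $\eta$ to be orthogonal to those of $\mathcal V$ with singular value above $1/2$. These are at most $8228|B|/c\le0.09|B|$ conditions.

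On the remaining space, (A.6) gives
$$
\|\eta\|_\circ\le\|X\|_P\le\tfrac1{10}\|h\|_*+\tfrac12\|\eta\|_\circ ,
$$
so both $\|\eta\|_\circ$ and $\|X\|_P$ are at most $\|h\|_*/5$. In particular the projection $(h,\eta)\mapsto h$ is injective, and its image has dimension at least $0.91|B|$. For $h\ne0$ in this image, (A.5) yields
$$
v^T\nu\le\Big(\frac1{25}+\frac25-\frac12\Big)\|h\|_*^2<0 .
$$
If $h$ vanishes on $B$, we leave $g$ unchanged there. Taking the direct sum over the components and the free coordinates outside $S$ completes the proof. $\square$

### Proof of Proposition 1

Let $\mathcal P$ be the convex hull of the indicator vectors of the members of $\mathcal B$. Choose $J\ge0$ such that $2^{-J}$ is at most the smallest positive $\pi_k$. Starting from $z=\pi$, we round $z$ successively to multiples of $\delta=2^{-J},\dots,1/2,1$, keeping $z\in\mathcal P$. Before the step of size $\delta$, every positive $z_k$ is at least $\delta/2$.

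**One step.** Coordinates that are already multiples of $\delta$ are left fixed. Parametrize the others by
$$
z_k(\xi)=\delta\lfloor z_k/\delta\rfloor+\delta(1+\xi_k)/2,
$$
and let $\xi^0$ correspond to the current $z$.

The set $\{\xi:z(\xi)\in\mathcal P\}$ is $1/2$-flexible. This is clear without a matroid. For a base polytope, the tight rank constraints at a point are spanned by those of a chain of sets (Lau, Ravi and Singh, 2011, Chapter 5). The successive differences of this chain are disjoint, and each has an integer sum of coordinates. The free coordinates are exactly those that are not multiples of $\delta$. So a difference that contains one free coordinate contains at least two. Preserving these sums thus takes at most $|F(\xi)|/2$ conditions, and the other inequalities remain valid under small moves.

Suppose that $\sum_kz_kA_k\preceq LI$. The matrices $\delta A_k/(2L)$ of the moving coordinates have sum at most $I$ and traces at most $\delta\varepsilon/(2L)$. Intersect the set above with those given by Propositions 3 and 4. The intersection is $0.73$-flexible and contains $\xi^0$.

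Proposition 2 now gives a random $z'\in\mathcal P$ whose coordinates are multiples of $\delta$. Its conditional mean is $z$, its conditional covariance matrix is at most four times its diagonal, and
$$
\Big\|\sum_k(z_k'-z_k)a_k\Big\|_\infty\le C_0\delta/2,\qquad
\Big\|\sum_k(z_k'-z_k)A_k\Big\|\le C_0\sqrt{L\delta\varepsilon}.
$$

**Summation.** The final vector is an integer point of $\mathcal P$, hence the indicator of a member of $\mathcal B$. Its mean is $\pi$. The errors on the totals add up to at most $C_0$, which is (3.1).

For (3.2), start from $L=1$ and replace $L$ by $L+C_0\sqrt{L\delta\varepsilon}$ at each step. This raises $\sqrt L$ by at most $C_0\sqrt{\delta\varepsilon}/2$. Since $\sum\sqrt\delta<4$, the final value satisfies $\sqrt L\le1+2C_0\sqrt\varepsilon$. The total matrix error is at most $L-1\le4C_0\sqrt\varepsilon+4C_0^2\varepsilon$.

Finally, the increments are martingale differences, so their covariance matrices add. The covariance matrix of $(I_k)$ is therefore at most four times its diagonal, which is $\operatorname{diag}(\pi_k(1-\pi_k))$. This is (3.3). $\square$

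### Proof of Proposition 5

We have $\sum_k\pi_ku_ku_k^T=I$. Apply Proposition 1 with probabilities $1/2$ and matrices $\pi_ku_ku_k^T$. This gives a partition $U=U_0\cup U_1$, which we fix, such that at $z=\pi$ both matrices
$$
G_i=\sum_{k\in U_i}z_ku_ku_k^T,\qquad i=0,1,
$$
are within $C\sqrt\varepsilon$ of $I/2$.

Choose $J$ with $4^{-J}\le\min_k\pi_k$. For $\delta=4^{-J},\dots,1/4,1$, we round first $U_0$ and then $U_1$ to multiples of $\delta$. Each rounding error is absorbed by the other half. We maintain
$$
\sum_kz_ku_k=\sum_k\pi_ku_k,\qquad I/4\preceq G_0,G_1\preceq I . \tag{A.7}
$$

Suppose that $U_i$ is being rounded, and write $G=G_{1-i}$. The positive coordinates of $z$ on $U_{1-i}$ are at least $\delta/4$, since that half is either still in its initial state or has just been rounded. For $k\in U_i$, define
$$
a_k=\big(\delta\,u_\ell^TG^{-1}u_k\big)_{\ell\in U_{1-i},\,z_\ell>0}.
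$$
Then
$$
|a_k|^2\le4\delta\sum_{\ell\in U_{1-i}}z_\ell(u_\ell^TG^{-1}u_k)^2=4\delta\,u_k^TG^{-1}u_k\le16\delta\varepsilon .
$$

Apply Proposition 1 to the fractional parts of $z_k/\delta$ for $k\in U_i$, with these vectors rescaled and with the matrices $\delta u_ku_k^T$. We obtain an unbiased rounding $z'$ that changes $G_i$ by at most $C\sqrt{\delta\varepsilon}$. Moreover, its error $e=\sum_{k\in U_i}(z_k'-z_k)u_k$ satisfies
$$
|\theta_\ell|\le C\sqrt{\delta\varepsilon},\qquad\text{where }\theta_\ell=u_\ell^TG^{-1}e,
$$
for all $\ell\in U_{1-i}$ with $z_\ell>0$.

Replace $z_\ell$ by $z_\ell(1-\theta_\ell)$ on $U_{1-i}$. Since $\sum_\ell z_\ell\theta_\ell u_\ell=e$, this restores the equality in (A.7). The correction has conditional mean zero, and it changes $G$ by at most $C\sqrt{\delta\varepsilon}$. All the matrix changes add up to at most $C\sqrt\varepsilon$, so (A.7) persists when $\varepsilon_0$ is small enough.

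Before its rounding at $\delta=1$, each coordinate is at most $(1/2+1/3)e^{C\sqrt\varepsilon}<1$. Just before the very last correction, $z$ is therefore the indicator of a sample $s$. Since $z$ is a martingale, the inclusion probabilities are $\pi_k$.

The last correction supplies the weights. Take $w_k=(1-\theta_k)/\pi_k$ on $s\cap U_0$ and $w_k=1/\pi_k$ on $s\cap U_1$. The equality in (A.7) is then the calibration equation, and $|\pi_kw_k-1|\le C\sqrt\varepsilon$.

If $\pi_k$ is an auxiliary variable, (A.7) implies $\sum_kz_k=n$. Before the last rounding, the coordinates on $U_0$ are integers, so those on $U_1$ have an integer sum. Using the fixed-size case of Proposition 1 in that step gives $|s|=n$. $\square$
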